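# Equimultiplicity of Functions on Singular Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Massey showed that constant Milnor number implies Thom's $a_f$ condition for families of functions on a singular space. We prove that it also forces the order of the functions along every Nash valuation to be constant. On a smooth space, this is the equimultiplicity theorem of Fernández de Bobadilla and Pełka. With the stratified Milnor number, our result holds on every analytic germ. Massey's single Betti number suffices on isolated singularities and on hypersurfaces, and we show by an example that it does not suffice in general.

## §0. Introduction.

Let $W$ be a reduced analytic subset of an open neighborhood $\mathcal U$ of the origin in $\mathbb C^n$, and let $Z$ be an irreducible component of the germ $(W,0)$, of dimension $d\ge1$. Let $\mathbb D$ be an open disc about $0$, and let $f:\mathbb D\times\mathcal U\to\mathbb C$ be analytic, with $f(t,0)\equiv0$. Write $f_t=f(t,\cdot)$. What does constancy of the Milnor number say about this family?

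For $W=\mathcal U$, it implies Thom's $a_f$ condition, by Lê and Saito [L-S]. It also implies that the multiplicity of $f_t$ is constant, by a much more recent theorem of Fernández de Bobadilla and Pełka [FdB-P].

Massey [M1] extended the first result to arbitrary $W$. Let $\Sigma_{\mathbb C}f_t$ be the set of points of $W$ at which the Milnor fibre of $f_t|_W$ does not have the complex cohomology of a point, and let $F_t$ be the Milnor fibre at the origin. Consider the hypothesis

**(H)** $\dim_0\Sigma_{\mathbb C}f_0\le0$, and the reduced Betti number $\tilde b_{d-1}(F_t)$ is independent of $t$ for small $t$.

The main theorem of [M1] deduces the $a_f$ condition for $(\mathbb D\times Z_{\rm reg},\mathbb D\times\{0\})$ from (H) and the assumption $f_0\in\mathfrak m_{Z,0}^2$. The characterization of $a_f$ in [M2] makes this last assumption unnecessary.

The second result does not extend literally. An example attributed to Henry shows that the multiplicity of $Z\cap V(f_t)$ can jump under (H), even on a normal surface; see [B-G], [A-R-T, §4], and Example 5.2. We shall show that the following orders of vanishing are the right replacement for the multiplicity.

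**Definition 0.1.** An *arc* in $(Z,0)$ is an element $\gamma\in(s\mathbb C[[s]])^n$ satisfying the equations of $Z$. Polynomials in the coefficients of $\gamma$ define a Zariski topology on the set of arcs, which has finitely many irreducible components [N]. A component $N$ is a *Nash component* if it contains an arc not lying in $\operatorname{Sing}Z$. Its *Nash valuation* is
$$v(h)=\min_{\gamma\in N}\operatorname{ord}_s h(\gamma(s)).$$

A smooth germ has one Nash valuation, the usual multiplicity. For a normal surface singularity, the Nash valuations are the orders along the exceptional curves of the minimal resolution [FdB-PP].

Let $\mathcal S$ be a Whitney stratification of $Z$ in which $\{0\}$ is a stratum. The *stratified Milnor number* $\mu_{\mathcal S}(f_t)$ counts the stratified critical points into which the origin splits under a generic perturbation of $f_t$ (Definition 1.1). Our main result, proved as Theorem 3.4, places no restriction on the singularities of $Z$.

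**Theorem 0.2.** *If $\mu_{\mathcal S}(f_t)$ is finite and independent of $t$, then, for every Nash valuation $v$ of $(Z,0)$, the order $v(f_t)$ is independent of $t$ for small $t$.*

It follows that the ordinary multiplicity of $Z\cap V(f_t)$ is constant when the tangent cone of $Z$ is generically reduced, and when $Z$ is a rational surface singularity (Corollary 5.1).

One would like to reach the same conclusion from (H) alone. This is possible for large classes of spaces, but not for all.

**Theorem 0.3.** *Assume* (H). *Then Thom's $a_f$ condition holds for $(\mathbb D\times Z_{\rm reg},\mathbb D\times\{0\})$ at the origin. Moreover, $v(f_t)$ is independent of small $t$, for every Nash valuation $v$ of $(Z,0)$, in each of the following cases:*

a) *$Z$ has at most an isolated singularity;*

b) *$W$ is a hypersurface, with arbitrary singularities;*

c) *$W$ is purely two-dimensional, or is a local complete intersection with $\dim\operatorname{Sing}W\le1$.*

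*On the other hand, there is a normal germ $W=Z$, and a family with $f_0\in\mathfrak m_{Z,0}^2$ satisfying* (H), *for which all Betti numbers of $F_t$ are constant and a Nash valuation of $f_t$ is not.*

The $a_f$ assertion is Massey's. The proof in [FdB-P] uses Floer homology of the monodromy and builds on work of McLean [Mc]; a relation between that homology and spaces of arcs was conjectured in [B-FdB-L-N]. The symplectic construction in [FdB-P] allows isolated ambient singularities, but the equimultiplicity theorem there concerns $\mathbb C^n$. We use neither that theorem nor Floer homology.

The proof rests on three ideas.

The first is to let $t$ depend on the variable $s$ of a disc $\gamma(s)$, with $t=0$ near the center. A perturbed Cauchy–Riemann equation for $\gamma$, in the spirit of Gromov [G], keeps $f(t(s),\gamma(s))$ holomorphic. The $a_f$ condition bounds the perturbation.

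The second is to solve this equation inside a singular space. We approximate it by holomorphic equations with finitely many parameters, whose solutions form a complex space, and apply degree theory. The maximality of a Nash component supplies the compactness.

The third is to use Whitney's conditions, through unique continuation, to keep the solutions out of the singular set almost everywhere.

Section 1 turns constancy of Milnor numbers into an inequality. Section 2 constructs the discs. Section 3 proves Theorem 0.2 and cases a) and c) of Theorem 0.3, and Section 4 proves case b). Section 5 contains the application to multiplicities and the counterexample.

## Section 1. MILNOR NUMBERS AND THE LÊ–SAITO INEQUALITY.

We keep the notation of the introduction, and shrink representatives of germs as needed. Stratifications are complex analytic, with finitely many connected strata. The letter $C$ denotes various constants.

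**Definition 1.1.** For a stratum $S$, let $\Lambda_S=\overline{T^*_S\mathcal U}$, and let
$$\mu_S(f_t)=(\operatorname{im}df_t\cdot\Lambda_S)_{(0,d_0f_t)}.$$
This is $0$ if the point is not in the intersection, and $\infty$ if it is a non-isolated point of it. Put $\mu_{\mathcal S}=\sum_{S\in\mathcal S}\mu_S$.

Each $\mu_S(f_t)$ is upper semicontinuous. Hence, if $\mu_{\mathcal S}(f_t)$ is finite and constant, so is each summand. Equivalently, for small $t$, the origin is the only stratified critical point of $f_t$ in a fixed neighborhood.

The next proposition is essentially known from [M1] and [M2]. We include a direct proof, modelled on Teissier's use of the normalized blow-up [Te1].

**Proposition 1.2.** *Suppose that $\mu_S(f_t)$ is finite and constant. For every $\varepsilon>0$, the following hold for all $(t,z)$ near the origin with $z\ne0$, and all $(z,\alpha)\in\Lambda_S$:*
$$d_zf_t\ne\alpha,\qquad |\partial_tf(t,z)|\le\varepsilon\,|d_zf_t-\alpha|.$$
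*In particular, $(\mathbb D\times(\overline S)_{\rm reg},\mathbb D\times\{0\})$ satisfies $a_f$ at the origin.*

*Proof.* The first assertion is conservation of intersection numbers.

Put $\ell=d_zf_t-\alpha$, a map from $\mathbb D\times\Lambda_S$ to $\mathbb C^n$. Since $\partial_tf(0,0)=0$, the inequality needs proof only near the point where $t=z=\ell=0$, if there is one. There, $(t,\ell)$ is a finite map between spaces of pure dimension $n+1$, and $z=0$ wherever $\ell=0$. The form $\alpha\cdot dz$ vanishes on $\Lambda_S$, so $\varphi=f-\ell\cdot z$ satisfies
$$d\varphi=\partial_tf\,dt-z\cdot d\ell.$$

Take the normalized blow-up of the ideal $(\ell_1,\dots,\ell_n)$. By finiteness, each component of its exceptional divisor covers $\mathbb D\times\mathbb P^{n-1}$. At a general point of such a component there are therefore coordinates $(t,x_2,\dots,x_n,u)$ with $\ell=u^k(1,x_2,\dots,x_n)$.

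Both $z$ and $\varphi$ vanish on $u=0$, and $\partial_u\varphi=-z\cdot\partial_u\ell$ is divisible by $u^k$. Hence $u^{k+1}$ divides $\varphi$, and so divides $\partial_t\varphi=\partial_tf$. By normality, the quotient of $\partial_tf$ by a local generator of the ideal is holomorphic and vanishes on the whole exceptional divisor. Properness gives the inequality.

Finally, relative conormal covectors have the form $\lambda\,df+\alpha$. The inequality shows that their limits at the origin have no $dt$ component. ∎

Now give $W$ a Whitney stratification, and let $\mathbb L_S$ be the complex link of $S$. Use the convention $\tilde b_{-1}(\emptyset)=1$. A stratum is *visible* if some $\tilde b_j(\mathbb L_S)$ is non-zero. The union $\Lambda_W$ of the $\Lambda_S$ over the visible strata is the micro-support of the constant sheaf $\mathbb C_W$.

**Theorem 1.3** ([M1, 3.6 and 3.10]). *The closure of $\Sigma_{\mathbb C}f_t$ is $\{z\mid(z,d_zf_t)\in\Lambda_W\}$. If it has dimension at most zero at the origin, then*
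$$\tilde b_k(F_t)=\sum_{S\ \mathrm{visible}}\tilde b_{k-\dim S}(\mathbb L_S)\,\mu_S(f_t).$$

Semicontinuity of the terms gives the following.

**Corollary 1.4.** *Under* (H), *$\mu_S(f_t)$ is finite and constant whenever $\tilde b_{d-1-\dim S}(\mathbb L_S)\ne0$. This includes the stratum whose closure is $Z$.*

Together with Proposition 1.2, this proves the $a_f$ assertion of Theorem 0.3.

## Section 2. DISCS IN A NASH COMPONENT.

The family $f$ plays no role in this section. Fix a Nash component $N$, with valuation $v$. Let $Z'$ be a proper analytic subset of $Z$ containing $\operatorname{Sing}Z\cup\{0\}$, and put $Z^\circ=Z-Z'$.

Let $B$ be a small closed ball about $0$. By coherence, there are finitely many holomorphic vector fields $V_i$ near $B$ which are tangent to $Z$ and span its tangent space at each smooth point.

Let $\Delta$ be the closed unit disc, and let $\|\cdot\|$ be the supremum norm on $\Delta$. For bounded $u$ and $\omega\ge0$, supported in $\Delta$, put
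$$Tu(s)=\frac1\pi\int\frac{u(\zeta)}{s-\zeta}\,dA(\zeta),\qquad I\omega(s)=\frac1\pi\int\frac{\omega(\zeta)}{|s-\zeta|}\,dA(\zeta).$$
Recall that $\bar\partial Tu=u$, where $\bar\partial=\partial/\partial\bar s$, and that $T:L^\infty(\Delta)\to C(\Delta)$ is compact. Also $Tu\in W^{1,p}_{\rm loc}$ for all $p<\infty$, which justifies our uses of the chain rule.

We begin by choosing a reference disc. Take a resolution $\nu:\tilde Z\to Z$ which is the blow-up of an ideal $(e_0,\dots,e_k)$ with zero set $\operatorname{Sing}Z\cup\{0\}$, and for which $\nu^{-1}(0)$ is a divisor with smooth components. Arcs not lying in this zero set lift to $\tilde Z$. Hence $N$ is the closure of the set of images of arcs centered on one component $E$ of $\nu^{-1}(0)$, and $v=\operatorname{ord}_E$.

Choose a polynomial $Q$ in the coefficients of arcs which vanishes on every other irreducible component of the arc space, but not identically on $N$. The jets of a given order centered on $E$ form a connected manifold. So there is a convergent arc in $\tilde Z$, transverse to $E$ at a point on no other component of $\nu^{-1}(Z')$, whose image $\gamma_0$ has $Q(\gamma_0)\ne0$. For any one given function $h$, we may also require $\operatorname{ord}h(\gamma_0)=v(h)$. These properties survive the substitution $s\mapsto\rho s$ for small $\rho\ne0$.

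After such a substitution, there is a coordinate polydisc $P=\{|y_i|<3\}$ in $\tilde Z$, mapped into the interior of $B$, such that
$$\gamma_0(s)=\nu(s,0,\dots,0),\qquad P\cap E=P\cap\nu^{-1}(Z')=\{y_1=0\}.$$
We may assume that $e_0$ generates the ideal on $P$. We may also assume that $y$ extends holomorphically to an open subset of the corresponding affine chart $\mathbb C^n\times\mathbb C^k$ which meets $\tilde Z$ in $P$. Then
$$\psi(z)=y\big(z,\,e_1(z)/e_0(z),\dots,e_k(z)/e_0(z)\big)$$
is holomorphic on an open set $O\subseteq\mathbb C^n$ with $O\cap Z=\nu(P-E)$, and it inverts $\nu$ on $O\cap Z$.

Let $\delta>0$ be small. In particular, every continuous $\gamma:\Delta\to\mathbb C^n$ with $\|\gamma-\gamma_0\|<2\delta$ maps $\Delta$ into the interior of $B$, and maps $\{1/4\le|s|\le1\}$ into $O$. For such a $\gamma$, write the Fourier expansion
$$\psi(\gamma(s))-(s,0,\dots,0)\sim\sum_{j\in\mathbb Z}q_js^j\qquad\text{on }|s|=1/2.$$

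**Definition 2.1.** A *test disc* is a continuous map $\gamma:\Delta\to Z$ such that:

- $\|\gamma-\gamma_0\|\le\delta$;
- $\bar\partial\gamma$ is a bounded function supported in $|s|\le1/4$;
- $q_j=0$ for $j>0$, and $q_0\in\mathbb C\times\{0\}^{d-1}$.

**Lemma 2.2.** *If $\delta$ is small enough, the following hold.*

i) *There is a holomorphic map $H$, from the $2\delta$-ball about $\gamma_0$ in $C(\Delta,\mathbb C^n)$ to $C(\Delta,\mathbb C^n)$, such that every test disc satisfies $\gamma=H(\gamma)+T\bar\partial\gamma$. The values of $H$ extend to uniformly bounded holomorphic maps on $|s|<3/2$.*

ii) *The only holomorphic test disc with $\gamma(0)=0$ is $\gamma_0$.*

iii) *There is $\epsilon>0$ such that every test disc with $\gamma(0)=0$ and $\|T\bar\partial\gamma\|\le2\epsilon$ satisfies $\|\gamma-\gamma_0\|<\delta$.*

*Proof.* i) The series $y_\gamma(s)=(s,0,\dots,0)+\sum_{j\le0}q_js^j$ converges for $|s|>1/2$. For small $\delta$, it maps $|s|=2$ into a fixed compact subset of $P$. Set
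$$H(\gamma)(s)=\frac1{2\pi i}\oint_{|\zeta|=2}\frac{\nu(y_\gamma(\zeta))}{\zeta-s}\,d\zeta.$$
For a test disc, $y_\gamma=\psi\circ\gamma$ on $1/2\le|s|\le1$. The maximum principle, applied to $\sum_{j\le0}q_js^j$, shows that $y_\gamma$ maps $1/2\le|s|\le2$ into $P$. Thus $\nu\circ y_\gamma$ continues $\gamma$ holomorphically out to $|s|=2$. The identity is now the Cauchy–Pompeiu formula.

ii) Let $\gamma$ be such a disc. For small $\delta$, we have $Q(\gamma)\ne0$, so the germ of $\gamma$ lies in $N$. Hence
$$\operatorname{ord}e_j(\gamma)\ge v(e_j)\ge v(e_0)\quad\text{for all }j.$$
By Rouché's theorem, $e_0\circ\gamma$ has exactly $v(e_0)$ zeros in $\Delta$, so all of them are at $0$. The quotients $e_j(\gamma)/e_0(\gamma)$ are therefore holomorphic. By the maximum principle, they are uniformly close to those for $\gamma_0$.

Consequently, $\gamma$ lifts to a holomorphic disc $y$ in $P$, with $y_1(0)=0$. This gives $q_j=0$ for $j<0$, and then $q_0=0$. So $\gamma=\gamma_0$.

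iii) Otherwise, there are test discs through $0$, at distance $\delta$ from $\gamma_0$, with $\|T\bar\partial\gamma\|\to0$. By i) and Montel's theorem, a subsequence converges uniformly to a holomorphic test disc. This contradicts ii). ∎

By i), test discs with a common bound on $|\bar\partial\gamma|$ form a relatively compact subset of $C(\Delta,\mathbb C^n)$. We now prove the main result of this section.

**Theorem 2.3.** *Let $\eta(s,z)$ be a continuous vector field, tangent to $Z^\circ$, with compact support in $\{0<|s|<1/4\}\times(Z^\circ\cap B)$. Suppose that $|\eta(s,z)|\le\omega(s)$ and $\|I\omega\|\le\epsilon$. Then there is a test disc $\gamma$, whose germ at $0$ lies in $N$, such that*
$$\bar\partial\gamma=\eta(s,\gamma).$$

*Proof.* Write $\eta=\sum_i a_i(s,z)V_i(z)$, with continuous $a_i$ compactly supported in the same open set. Take a fine partition of unity $\{\rho_j\}$ on $\Delta$, and points $s_j\in\operatorname{supp}\rho_j$. Discard those $j$ for which all $a_i(s_j,\cdot)$ vanish. The remaining supports lie in a fixed compact subset of $0<|s|<1/4$. For $w=(w_{ij})\in\mathbb C^K$, put
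$$U_w(s,z)=\sum w_{ij}\rho_j(s)V_i(z),\qquad a(\gamma)=\big(a_i(s_j,\gamma(s_j))\big)\in\mathbb C^K.$$

Let $\mathcal M$ be the set of pairs $(\gamma,w)$ such that $\gamma$ is a test disc with $\|\gamma-\gamma_0\|<\delta$, its germ lies in $N$, and $\bar\partial\gamma=U_w(s,\gamma)$.

*Step 1: $\mathcal M$ is a finite-dimensional complex space.* It lies in the zero set of the holomorphic map
$$(\gamma,w)\longmapsto\gamma-H(\gamma)-TU_w(\cdot,\gamma).$$
The derivative of this map in $\gamma$ is the identity plus a compact operator. By the implicit function theorem, the zero set is locally an analytic subset of a finite-dimensional complex submanifold.

Within this zero set, $\mathcal M$ is defined by the equations of $Z$ at each $\gamma(s)$, the conditions on the $q_j$, and the equations of $N$. All of these are holomorphic equations, since the Taylor coefficients at $0$ are integrals over a fixed small circle. The common zero set of any family of holomorphic functions on a finite-dimensional complex space is analytic.

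*Step 2: the dimension of $\mathcal M$ at $(\gamma_0,0)$ is $K$.* By Lemma 2.2.ii, this point is the whole fibre of $w:\mathcal M\to\mathbb C^K$ over $0$. So it suffices to find a local section of $w$.

Lift $U_w$ to a field $\tilde U_w$ on $P-E$. For small $w$, the implicit function theorem solves
$$y=(s,0,\dots,0)+T\tilde U_w(\cdot,y)-\big((T\tilde U_w(\cdot,y))_1(0),0,\dots,0\big)$$
near $y=(s,0,\dots,0)$. The equation makes sense because the $\rho_j$ vanish near $s=0$. The solution has $y(0)\in E$. Outside $|s|\le1/4$, the Cauchy transform involves only negative powers of $s$. Hence $(\nu\circ y,w)\in\mathcal M$.

*Step 3: a degree argument.* Let $\mathcal M_0$ be the union of the $K$-dimensional irreducible components of $\mathcal M$. Consider the continuous maps
$$G_\lambda:\mathcal M_0\to\mathbb C^K,\qquad G_\lambda(\gamma,w)=w-\lambda a(\gamma),\qquad0\le\lambda\le1.$$
At a zero of $G_\lambda$, $|\bar\partial\gamma|$ is bounded independently of the partition, so these discs are equicontinuous. It follows that $\bar\partial\gamma-\lambda\eta(s,\gamma)$ tends to $0$ with the mesh, uniformly over all zeros. For a fine partition, therefore, $\|T\bar\partial\gamma\|\le2\epsilon$. By Lemma 2.2.i and iii, the zeros form a compact subset of $\mathcal M_0\times[0,1]$.

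Pull back the generator of $H^{2K}(\mathbb C^K,\mathbb C^K-\{0\})$ by $G_\lambda$, and evaluate it on the Borel–Moore fundamental class of $\mathcal M_0$. By compactness, the resulting degree is independent of $\lambda$. For $\lambda=0$, it is the local degree of a finite holomorphic map, so it is positive. Thus $G_1$ has a zero.

As the mesh tends to $0$, a subsequence of these discs converges to the required solution. Its germ lies in $N$ because $N$ is closed and all of the discs are holomorphic on a fixed neighborhood of $0$. ∎

## Section 3. FAMILIES ON AN ARBITRARY SPACE.

Let $\mathcal S$ be a Whitney stratification of $Z$ with $\{0\}$ as a stratum. We take $Z'$ to be the union of the strata of dimension less than $d$.

**Definition 3.1.** A continuous $\mathbb C^n$-valued field $\xi$ on an open subset of $Z-\{0\}$ is *tame* if, near each point $z_0$,
$$|d_zg(\xi(z))|\le C|g(z)|,$$
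where $g$ is a local holomorphic submersion defining the stratum through $z_0$. If $\xi$ depends on $t$, we require this locally uniformly in $t$.

Tame fields are tangent to the strata. They can be added and multiplied by continuous complex functions.

**Lemma 3.2.** *Suppose that $\mu_{\mathcal S}(f_t)$ is finite and constant. After shrinking $\mathbb D$ and $B$, there are on $(Z\cap B)-\{0\}$:*

i) *a bounded tame field $\xi(t,z)$ with $d_zf_t(\xi)=-\partial_tf$;*

ii) *for each $t$, a tame field $\theta$ such that $|\theta(z)|\le|z|$ and $\phi(z):=d_zf_t(\theta)$ is real and positive.*

*Proof.* A complex Whitney stratification satisfies Verdier's condition (w) [Te2]. So any vector tangent to the stratum through $z_0$ extends locally to a rugose stratified vector field $e$ [V, §4]. Rugosity means that, near each point of each stratum $S$,
$$|e(z)-e(z')|\le C|z-z'|\qquad(z\in Z,\ z'\in S).$$
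Taking $z'$ nearest to $z$, and using $d_{z'}g(e(z'))=0$, we see that $e$ is tame.

Fix $(t_0,z_0)$ with $z_0\ne0$. Proposition 1.2 gives a unit vector $e(z_0)$, tangent to the stratum, with $|df_{t_0}(e)|>|\partial_tf|$ at that point. Near it, $-\partial_tf\cdot e/df_t(e)$ is tame and has norm less than $1$. A partition of unity gives $\xi$.

In the same way, we find a tame $\theta_1$ with $df_t(\theta_1)=1$. Put $\theta=|z|\,\theta_1/(1+|\theta_1|)$. ∎

We extend $\xi$, $\theta$ and $\phi$ by zero at $z=0$. Then $\theta$ and $\phi$ are continuous.

**Lemma 3.3.** *Let $\Omega\subseteq\mathbb C$ be a domain, and let $\gamma:\Omega\to Z$ be continuous, with $\bar\partial\gamma$ locally bounded. Suppose that, near each $s_0$,*
$$|\bar\partial(g\circ\gamma)|\le C|g\circ\gamma|,$$
*where $g$ defines the stratum through $\gamma(s_0)$. If $\gamma(\Omega)$ meets $Z^\circ$, then $\gamma^{-1}(Z')$ is countable.*

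*Proof.* The inequality says that $\bar\partial(g\circ\gamma)=A\cdot(g\circ\gamma)$ for a bounded matrix function $A$. By the Carleman similarity principle [McD-S, 2.3.5], $g\circ\gamma$ is locally a continuous invertible matrix times a holomorphic vector. Hence, for each stratum $S$, every point of $\gamma^{-1}(S)$ is either isolated in that set or interior to it.

Suppose that $\gamma^{-1}(S)$ has non-empty interior $\Omega'$ for some $S\subseteq Z'$, and take such an $S$ of least dimension. A boundary point of $\Omega'$ in $\Omega$ cannot map to $S$, so it maps to a stratum of smaller dimension. Those strata have discrete, hence countable, preimages. A countable set does not disconnect $\Omega$, so $\Omega'$ is dense. Then $\gamma(\Omega)\subseteq Z'$, a contradiction. Thus each $\gamma^{-1}(S)$ with $S\subseteq Z'$ is discrete. ∎

**Theorem 3.4.** *If $\mu_{\mathcal S}(f_t)$ is finite and constant, then $v(f_t)$ is constant near $t=0$ for every Nash valuation $v$.*

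*Proof.* Let $m=\min_tv(f_t)$, so that $1\le m<\infty$. The set of $t$ with $v(f_t)>m$ is a proper analytic subset of $\mathbb D$. It therefore suffices to derive a contradiction from the assumption
$$v(f_0)>m.$$

Choose $\gamma_0$ as in Section 2, so that the coefficient $c(t)$ of $s^m$ in $f_t(\gamma_0(s))$ is not identically zero. Fix $\delta$ and $\epsilon$ as in Lemma 2.2.

Let $\chi$ be a smooth non-decreasing function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\chi_r(s)=\chi(|s|/r)$. By scaling,
$$I|\bar\partial\chi_r|(s)\le C\min(1,r/|s|).$$
In polar coordinates, one sees that $d\sigma_r=(\pi s)^{-1}\bar\partial\chi_r\,dA$ is a probability measure on $r\le|s|\le2r$.

For $0<r<1/8$, put $\tau=t\chi_{r^2}$ and $c=c(t)$, and define
$$\eta(s,z)=\xi(\tau(s),z)\,\bar\partial\tau-c\,r^{-1/2}s^m\,\theta(z)\,\bar\partial\chi_r.\tag{1}$$
The first term moves the parameter from $0$ to $t$. The second will force the limiting disc through the origin. Since $m\ge1$,
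$$|\eta|\le\omega_r:=C|t|\,|\bar\partial\chi_{r^2}|+Cr^{1/2}|\bar\partial\chi_r|,$$
with $C$ independent of $t$ and $r$. Fix $t\ne0$ so small that $c\ne0$ and $\|I\omega_r\|\le\epsilon$ for all small $r$. We also have
$$\sup_{|s|\ge r}I\omega_r\longrightarrow0\quad\text{as }r\to0.\tag{2}$$

*Step 1: a disc for each small $r$.* Multiply $\eta$ by continuous cut-off functions $\beta_j(z)\in[0,1]$, which vanish near $Z'$ and equal $1$ at distance at least $1/j$ from $Z'$. Theorem 2.3 gives discs $\gamma^j$. Pass to a subsequence along which $\gamma^j\to\gamma$ uniformly and $\beta_j\circ\gamma^j\to\beta$ weak-$*$.

The limit $\gamma$ is a test disc with germ in $N$, and $|\bar\partial\gamma|\le\omega_r$. Where $\gamma(s)\ne0$ or $|s|>2r^2$, the field $\eta$ is continuous at $(s,\gamma(s))$. Hence, almost everywhere on that set,
$$\bar\partial\gamma=\beta(s)\,\eta(s,\gamma).$$
Here $0\le\beta\le1$, and $\beta=1$ almost everywhere on $\gamma^{-1}(Z^\circ)$.

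*Step 2: the cut-off disappears.* Note that $\gamma$ maps $|s|\ge1/4$ into $Z^\circ$. Lemma 3.3 applies on the annulus $\Omega_1=\{2r^2<|s|<1\}$, because $\theta$ is tame and $|\theta|\le|z|$. In particular, $\Omega_1-\gamma^{-1}(0)$ is connected. Let $\Omega$ be the component of $\{|s|<1,\ \gamma(s)\ne0\}$ containing it. By tameness, Lemma 3.3 also applies on $\Omega$. Thus $\bar\partial\gamma=\eta(s,\gamma)$ almost everywhere on $\Omega\cup\Omega_1$.

On the open unit disc, define $h(s)=f(\tau(s),\gamma(s))$ for $s\in\Omega$, and $h=0$ elsewhere. Since $f(\cdot,0)\equiv0$, the function $h$ is continuous, and it equals $f(\tau,\gamma)$ on $\Omega\cup\Omega_1$. There, the chain rule and Lemma 3.2 give
$$\bar\partial h=-c\,r^{-1/2}s^m\,\phi(\gamma)\,\bar\partial\chi_r.\tag{3}$$
On $|s|<r$, the continuous function $h$ is holomorphic wherever it is non-zero. By Radó's theorem, it is holomorphic on all of $|s|<r$. So (3) holds on the whole disc.

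Moreover, $h$ has order greater than $m$ at $0$. Indeed, either $h$ vanishes identically near $0$, or a punctured neighborhood of $0$ lies in $\Omega$. In the second case, $h=f_0\circ\gamma$ near $0$, and this has order at least $v(f_0)$.

Write $\gamma_r$ for $\gamma$. Stokes' theorem, applied to $h/s^{m+1}$, gives
$$\frac1{2\pi i\,c}\oint_{|s|=1}\frac{f_t(\gamma_r(s))}{s^{m+1}}\,ds=-r^{-1/2}\int\phi(\gamma_r)\,d\sigma_r.\tag{4}$$

*Step 3: let $r\to0$.* Along a subsequence, $H(\gamma_r)$ converges uniformly to a holomorphic map $p$. By (2) and Lemma 2.2.i,
$$\sup_{r\le|s|\le1}|\gamma_r-p|\longrightarrow0.$$
Hence $p$ is a holomorphic test disc, and $\int\phi(\gamma_r)\,d\sigma_r\to\phi(p(0))$.

The left side of (4) is bounded, so $\phi(p(0))=0$. Therefore $p(0)=0$, and $p=\gamma_0$ by Lemma 2.2.ii. The left side of (4) thus tends to $1$. But the right side is real and non-positive. This is the desired contradiction. ∎

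**Corollary 3.5.** *Cases* a) *and* c) *of Theorem 0.3 hold.*

*Proof.* In case a), use the stratification $\{Z-\{0\},\{0\}\}$. Corollary 1.4 gives the hypothesis of Theorem 3.4, since $\mu_{\{0\}}=1$.

In case c), a Whitney stratification of $W$ near $0$ consists of the origin, the punctured branches of the singular set, and the components of what remains. The set $Z$ is a union of these strata. By Corollary 1.4, it is enough to check that $\tilde b_{d-2}(\mathbb L_S)\ne0$ for each singular branch $S$.

For a surface, the number of points of $\mathbb L_S$ is the multiplicity of $W$ along $S$, which is at least $2$. For a complete intersection, $\mathbb L_S$ is the Milnor fibre of a non-smooth isolated complete intersection singularity of dimension $d-2$, whose Milnor number is positive [Lo]. ∎

## Section 4. THE SPECIAL CASE OF HYPERSURFACES.

Under (H), $f_0$ may have non-isolated critical points on invisible strata, and then Theorem 3.4 does not apply. For a hypersurface $W=V(g)$, we avoid this difficulty by letting the discs leave $W$, while keeping $g\circ\gamma$ holomorphic.

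We use one known fact: every limit of covectors $\lambda_i\,d_{z_i}g$ at a point of $W$ lies in $\Lambda_W$. Indeed, these limits form the micro-support of the nearby cycles of $g$. That set lies in the micro-support of the extension by zero of $\mathbb C_{\mathcal U-W}$ ([BMM]; see the statement in [M2, §3]), which is contained in the union of $\Lambda_W$ and the zero section.

**Lemma 4.1.** *Assume* (H), *with $W=V(g)$. After shrinking $\mathbb D$ and $B$, there are an integer $L\ge1$ and a measurable field $\xi(t,z)$ on $\mathbb D\times B$ such that*
$$|\xi|\le1,\qquad dg(\xi)=0,\qquad|df_t(\xi)+\partial_tf|\le C|g|^{1/L}.$$
*For each $t$, there is also a measurable field $\theta$ with $|\theta|\le1$ and $dg(\theta)=0$, such that $\phi=df_t(\theta)$ is continuous, non-negative, and positive on $W-\{0\}$.*

*Proof.* The complex $\mathbb C_W[d]$ is perverse, so every visible stratum has $\tilde b_{d-1-\dim S}(\mathbb L_S)\ne0$. Proposition 1.2 therefore applies to all of $\Lambda_W$.

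Let $\kappa(t,z)$ be the norm of $d_zf_t$ on $\ker d_zg$, that is, the distance from $d_zf_t$ to $\mathbb C\,d_zg$. By the fact quoted above, at every small $(t_0,z_0)$ with $z_0\in W-\{0\}$,
$$\liminf_{(t,z)\to(t_0,z_0)}\kappa(t,z)\ \ge\ \operatorname{dist}\big(d_{z_0}f_{t_0},(\Lambda_W)_{z_0}\big)\ >\ |\partial_tf(t_0,z_0)|.$$
So the closure of the subanalytic set $\{\kappa\le|\partial_tf|\}$ meets $\{g=0\}$ only where $z=0$. By Łojasiewicz's inequality, $|z|\le C|g|^{1/L}$ on this set, for some $L$.

Put $\xi=0$ on this set; the required estimate holds there because $|\partial_tf|\le C|z|$. Elsewhere, let $\xi$ be the shortest vector in $\ker dg$ with $df_t(\xi)=-\partial_tf$.

Finally, put $\phi(z)=\inf_{z'\in B}\big(\kappa(t,z')+|z-z'|\big)$. This function is continuous, is at most $\kappa(t,z)$, and is positive on $W-\{0\}$. Let $\theta$ be the shortest vector in $\ker dg$ with $df_t(\theta)=\phi$. ∎

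**Theorem 4.2.** *If $W$ is a hypersurface and* (H) *holds, then $v(f_t)$ is constant near $t=0$ for every Nash valuation $v$ of $(Z,0)$.*

*Proof.* As before, suppose that $v(f_0)>m=\min_tv(f_t)$. We first replace the Nash component $N$ by a set of jets.

Let $J_l$ be the space of polynomial maps $\mathbb C\to\mathbb C^n$ of degree at most $l$, and let $j_l$ denote truncation at order $l$. Put
$$W_l=\{p\in J_l\mid p(0)=0,\ g\circ p\equiv0\bmod s^{l+1}\}.$$
A general arc of $N$ lies in no other component of $W$, so $N$ is also a component of the arc space of $(W,0)$. Choose $Q$ as in Section 2, for this larger arc space. Say that $Q$ involves coefficients of order at most $l_0$, where $l_0\ge m$.

The sets $j_{l_0}(W_l)$ are constructible and decrease with $l$. Since $\mathbb C$ is uncountable, their intersection is the set of truncated arcs. Their closures stabilize, and a very general point of each component of the stable closure lies in all of them. So, for large $l$, the set $j_{l_0}(W_l)$ lies in the closure of the set of truncated arcs.

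Fix such an $l>Lm$, and let $A$ be an irreducible component of $W_l$ containing $j_l(N)$. As $Q$ is not identically zero on $A$, we have $j_{l_0}(A)\subseteq\overline{j_{l_0}(N)}$. Hence $f_0$ has order greater than $m$ along every element of $A$.

Choose a general $p_0\in A$. It is a smooth point of the reduced variety $W_l$, and the coefficient $c(t)$ of $s^m$ in $f_t\circ p_0$ is not identically zero. After rescaling $s$, the set $p_0(\Delta)$ lies in the interior of $B$. Choose a linear map $\ell:J_l\to\mathbb C^{\dim A}$ which gives local coordinates on $W_l$ at $p_0$. For small $\delta$, the only point of $W_l$ in
$$\Pi=\{p\in J_l\mid\ell(p)=\ell(p_0),\ \|p-p_0\|\le\delta\}$$
is $p_0$.

Let $\epsilon$ be small, and choose $t$ and $\omega_r$ as in the proof of Theorem 3.4. For fixed small $r$, define $\eta$ by (1), using mollifications of the fields of Lemma 4.1. These are continuous and have the same bounds. They satisfy the relations of that lemma up to errors which tend uniformly to zero.

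Take $\rho_j$ and $s_j$ as in Theorem 2.3. For $a\in A$ and vectors $w_j\in\mathbb C^n$, put
$$u=\sum\rho_jw_j,\qquad p=a-j_l(Tu),\qquad\gamma=p+Tu,$$
so that $j_l\gamma=a$. On the open set of $(a,w)$ where $\|p-p_0\|<\delta$ and $\|Tu\|<3\epsilon$, consider the equations
$$\ell(p)=\ell(p_0),\qquad w_j=\lambda\,\eta(s_j,\gamma(s_j)),\qquad0\le\lambda\le1.$$
For $\lambda=0$, there is one solution, and it is non-degenerate.

If the partition and the mollification are fine enough, every solution has $\|Tu\|\le2\epsilon$, and $\bar\partial(g\circ\gamma)$ is as small as we please. The latter function vanishes on $|s|<r^2/2$, and $g\circ\gamma$ has order greater than $l$ at $0$. By Stokes' theorem, the integrals
$$\oint_{|s|=1}g(\gamma)\,s^{-j-1}ds,\qquad0\le j\le l,$$
are then as small as we please.

Thus $p(0)$ and the first $l+1$ coefficients of $g\circ p$ are $O(\epsilon)$, with a constant independent of $t$ and $r$. Since $\Pi$ is compact and $\Pi\cap W_l=\{p_0\}$, a small enough initial choice of $\epsilon$ forces $\|p-p_0\|\le\delta/2$. So the solution set is compact, and the degree argument of Theorem 2.3 gives a solution for $\lambda=1$.

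Pass to the limit in the partition and the mollification. We obtain $\gamma_r=p_r+Tu_r$, with $p_r\in\Pi$, $|u_r|\le\omega_r$ and $j_l\gamma_r\in A$, such that $g\circ\gamma_r$ is holomorphic. By the Schwarz lemma, $|g(\gamma_r(s))|\le C|s|^{l+1}$.

The function $h=f(\tau,\gamma_r)$ has order greater than $m$ at $0$. It satisfies (3) up to an error bounded by $C|s|^{(l+1)/L}|\bar\partial\tau|$. So (4) holds up to an error $O\big(r^{2((l+1)/L-m)}\big)$, which tends to $0$.

Along a subsequence, $p_r\to p\in\Pi$, and by (2), $g\circ p\equiv0\bmod s^{l+1}$. In particular, $p(0)\in W$. As in Step 3 of Theorem 3.4, $\phi(p(0))=0$, so $p(0)=0$. Hence $p\in\Pi\cap W_l$, that is, $p=p_0$. Now (4) gives the same contradiction as before. ∎

## Section 5. MULTIPLICITIES AND COUNTEREXAMPLES.

We first return to the ordinary multiplicity.

**Corollary 5.1.** *Assume the hypothesis of Theorem 0.2, or assume* (H) *together with one of* a), b), c). *Suppose that the tangent cone of $(Z,0)$ is generically reduced, or that $(Z,0)$ is a rational surface singularity. Then the multiplicity of $\mathcal O_{Z,0}/(f_t)$ is independent of small $t$.*

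*Proof.* By Rees's formula [Rs], this multiplicity is $\sum_Ed_E\operatorname{ord}_E(f_t)$. Here $E$ runs over the exceptional components of the normalized blow-up of the maximal ideal, and the $d_E$ do not depend on the function. It is enough to show that each $\operatorname{ord}_E$ is a Nash valuation.

In the first case, the blow-up and its exceptional Cartier divisor are smooth along a dense Zariski open subset $E^\circ$ of each component. The arcs with $\gamma'(0)\ne0$ and $[\gamma'(0)]\in E^\circ$ form a Zariski open set. They are exactly the images of the arcs transverse to $E^\circ$, so this set is irreducible. Its closure is a Nash component, with valuation $\operatorname{ord}_E$.

In the second case, each $E$ appears on the minimal resolution [Ar], and [FdB-PP] applies. ∎

*Example 5.2.* Some condition on $Z$ is needed in Corollary 5.1. Here is a small variant of Henry's example. Let $Z=V(x^2+y^3+z^6)$ and $f_t=yz+tx$. Everything is homogeneous for the weights $(3,2,1)$, and $f_0$ has no critical points on $Z-\{0\}$. The same is then true of $f_t$ for small $t$, so the Milnor number is constant.

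The curve $Z\cap V(f_t)$ has multiplicity $4$ for $t=0$, and $3$ for $t\ne0$. The only Nash valuation is given by the weights, and it takes the value $3$ on every $f_t$.

It remains to prove the last assertion of Theorem 0.3.

**Theorem 5.3.** *There is a normal germ $W=Z$ and a family $f_t$ with the following properties: $f_0\in\mathfrak m_{Z,0}^2$; the origin is an isolated point of $\Sigma_{\mathbb C}f_0$; all Betti numbers of $F_t$ are constant; and, for some Nash valuation $v$,*
$$v(f_0)=3,\qquad v(f_t)=2\quad(t\ne0).$$

*Proof.* Let $X\subseteq\mathbb C^4$ be the cone over a smooth quartic surface $R$. Let $q$ be a general quadratic form, so that $q$ is a submersion on $X-\{0\}$. The vanishing cohomology $M=H^*(X,X\cap q^{-1}(1);\mathbb C)$ is concentrated in degree $3$ [Lo].

Choose $k>\max(1,\dim M)$. Let $Y=X^k/\mathfrak S_k$, embedded in affine space by homogeneous invariants. Let $h$ be the function on $Y$ induced by $q(x_1)+\dots+q(x_k)$.

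*Step 1: $\Sigma_{\mathbb C}h$ is empty.* The vanishing cycles of $h$ are the invariant part of the direct image of the vanishing cycles on $X^k$. At a point with some $x_i\ne0$, the function on $X^k$ is locally a projection from a product, so these vanish.

At the origin, the Sebastiani–Thom isomorphism [M3] identifies them with $M^{\otimes k}$. This isomorphism is induced by the cross product, so $\mathfrak S_k$ acts with the Koszul signs. As $M$ has odd degree, the invariant part is $\bigwedge^kM=0$. By Theorem 1.3, $d_0h\notin\Lambda_Y$.

*Step 2: the family.* Let $D>4$ be a multiple of twice the degree of each generating invariant. The invariants of degree $D$ lie in $\mathfrak m_{Y,0}^2$, and their only common zero is the origin. Let $G$ be a general one.

Partition $V(h)-\{0\}$ into finitely many smooth $\mathbb C^*$-invariant pieces, each contained in a stratum of the canonical Whitney stratification of $Y$. By Bertini's theorem, $0$ is a regular value of $G$ on each piece. By Euler's identity, so is every other value. Put
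$$Z=Y\times\mathbb C,\qquad f_t(y,w)=w\,h(y)+G(y)+tw^2.$$
The space $Z$ is normal and irreducible, and $f_0\in\mathfrak m_{Z,0}^2$.

The covector $df_0$ lies in $\Lambda_Z$ exactly when $h(y)=0$ and $w\,d_yh+d_yG\in\Lambda_Y$. If $y\ne0$, Whitney's condition a) would make $y$ a critical point of $G$ on its piece, which is impossible. If $y=0$, Step 1 forces $w=0$. So the origin is the only such point.

Give $w$ the weight $D-2$, and give $t$ the negative weight $4-D$. Then $f$ is homogeneous. Suppose that there were non-zero points $z_i\to0$, and $t_i\to0$, with $d_{z_i}f_{t_i}\in\Lambda_Z$. Rescale so that $z_i$ lies on the unit sphere; this only decreases $|t_i|$. A limit would be a non-zero point at which $df_0\in\Lambda_Z$, and there is none.

Hence $\mu_S(f_t)$ is finite and constant for every visible stratum. By Theorem 1.3, all Betti numbers of $F_t$ are constant. Since $d_0f_0=0$, the open stratum contributes positively to $\tilde b_{d-1}(F_0)$. So the origin does belong to $\Sigma_{\mathbb C}f_0$.

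*Step 3: the valuation.* Consider the $k$-tuples of arcs in $(X,0)$ with non-zero initial velocities, and let $N$ be the closure of their images in the arc space of $(Y,0)$. This is the irreducible set of arcs attached to the exceptional divisor of $(\operatorname{Bl}_0X^k)/\mathfrak S_k$. Its valuation is the degree. We show that $N$ is a Nash component, adapting an argument of Lejeune-Jalabert and Reguera [LJ-R].

Suppose not. Reguera's curve selection lemma [Re, 4.8] then gives an algebraically closed field $\mathbb K\supseteq\mathbb C$ and a morphism
$$\operatorname{Spec}\mathbb K[[s,u]]\to Y$$
sending $\{s=0\}$ to the origin. Viewed as a family of arcs in $s$, its member at $u=0$ is the generic point of $N$, and its generic member is not in $N$.

Taking directions defines a rational map $Y\dashrightarrow\operatorname{Sym}^kR$. Resolve the composite map from $\operatorname{Spec}\mathbb K[[s,u]]$ by blowing up points. If any blow-up is needed, the exceptional fibre is a connected union of projective lines. The point where it meets the strict transform of $\{u=0\}$ maps to the generic point of $\operatorname{Sym}^kR$.

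Now $\operatorname{Sym}^kR$ is not uniruled, since it is birational to a Hilbert scheme of points on a K3 surface, which has trivial canonical bundle [Be]. So a line through that point is contracted, and by connectedness so is the whole fibre. The composite is therefore a morphism, sending the closed point to the generic point. By Hensel's lemma, it lifts to $R^k$.

Over the tuples of non-zero vectors with distinct directions, $X^k\to Y$ is the pull-back of $R^k\to\operatorname{Sym}^kR$. So our morphism lifts to $X^k$ generically. Since $X^k\to Y$ is finite and $\mathbb K[[s,u]]$ is normal, it lifts everywhere.

We obtain $k$ families of arcs in $(X,0)$. Their velocities are non-zero at $u=0$, and hence generically. So the generic member lies in $N$, a contradiction.

The product of $N$ with the arc space of $(\mathbb C,0)$ is thus a Nash component of $(Z,0)$. Its valuation has $v(w)=1$, $v(h)=2$ and $v(G)=D$. Hence $v(f_0)=3$, while $v(f_t)=2$ for $t\ne0$. ∎

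## §6. Concluding remarks.

The Betti number used in [M1] controls Thom's condition on every space. Theorem 5.3 shows that it does not always control Nash valuations, since arcs can detect strata which are invisible to complex cohomology. Counting critical points on all strata, as in Theorem 0.2, repairs this on every space.

We have not decided whether (H) suffices for all local complete intersections. The remaining case has codimension at least two and a singular set of dimension at least two. We have also not treated essential valuations which are not Nash valuations, or families in which the space itself varies.
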